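\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\F{{\mathbb F}} \def\Z{{\mathbb Z}}
\def\cR{{\mathcal R}} \def\cS{{\mathcal S}} \def\cN{{\mathcal N}} \def\cQ{{\mathcal Q}} \def\cX{{\mathcal X}}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\cl{{\rm cl}}
\newcommand\op{{\rm op}}

\begin{document}
\title{Equivalence relations with only amenable subquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an ergodic probability-measure-preserving equivalence relation that is not hyperfinite, although no non-amenable countable group acts freely inside it or is a quotient of one of its subrelations. Moreover, every cocycle from a non-hyperfinite subrelation to a countable group has non-hyperfinite kernel. Thus the non-amenability of an equivalence relation need not be witnessed by any countable group.
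\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $(X,\mu)$ is a standard probability space and $\cR$ is a Borel equivalence relation on $X$ that has countable classes and preserves $\mu$. Null sets are ignored. A {\bf subrelation} of $\cR$ is a Borel equivalence relation $\cS\subset\cR$ defined on a Borel set $B\subset X$ of positive measure. Its {\bf full group} $[\cS]$ consists of the Borel bijections of $B$ with graph in $\cS$. We call $\cS$ {\bf hyperfinite} if it is an increasing union of relations with finite classes. By \cite{CFW81} this is the same as being amenable. A {\bf cocycle} into a countable group $\Gamma$ is a Borel map $c:\cS\to\Gamma$ with $c(x,y)c(y,z)=c(x,z)$, and its {\bf kernel} is the subrelation $\Ker(c)=c^{-1}(e)$.

Normal subrelations and their quotients were introduced in \cite{FSZ89}. A relation {\bf surjects} onto $\Gamma$ if $\Gamma$ is its quotient by an ergodic normal subrelation, and it is {\bf large} if it surjects onto every countable group. Bowen \cite{Bo17} exhibited relations with no nontrivial quotient of this kind. He also showed that ergodic treeable relations of cost $>1$ are large, under an ergodicity hypothesis now known to be automatic (see \cite{MT17}). His simple relations come from free actions of non-amenable groups, so groups still appear in them as subobjects. The next definition treats subobjects and quotients together.

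\begin{defn}
A countable group $\Gamma$ is a {\bf subquotient} of $\cR$ if there are a subrelation $\cS$, a cocycle $c:\cS\to\Gamma$ and elements $\theta_\gamma\in[\cS]$ such that $c(x,\theta_\gamma x)=\gamma$ for all $\gamma\in\Gamma$ and a.e.\ $x$.
\end{defn}

If the kernel is trivial, this says that $\Gamma$ acts freely on a set of positive measure with orbits inside $\cR$-classes. If the kernel is ergodic, it says that $\cS$ surjects onto $\Gamma$.

A hyperfinite relation has only amenable subquotients, and the converse holds in many cases. Gaboriau and Lyons \cite{GL09} found a free action of $\F_2$ inside the Bernoulli shift $[0,1]^\Gamma$ of every non-amenable group. This was extended to Bernoulli extensions of non-amenable relations in \cite{BHI18} and to relations acting on bundles of hyperbolic spaces in \cite{Bo18}. Gaboriau and Lyons asked whether every non-amenable ergodic relation contains such an action. One can ask for much less: allow any non-amenable group in place of $\F_2$, and allow it to be a quotient of a subrelation. Our main result is that even this fails.

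\begin{thm}\label{thm:1}
There is an ergodic probability-measure-preserving equivalence relation $\cR$ that is not hyperfinite and all of whose subquotients are amenable.
\end{thm}

The relation is generated by a non-free profinite action of $\F_2$. The proof of Theorem \ref{thm:1} uses the following property of it, which concerns arbitrary cocycles.

\begin{thm}\label{thm:2}
The relation $\cR$ of Theorem \ref{thm:1} can be chosen so that, for every non-hyperfinite subrelation $\cS$ and every cocycle $c$ from $\cS$ to a countable group, $\Ker(c)$ is not hyperfinite.
\end{thm}

\begin{cor}\label{cor:3}
No subrelation of $\cR$ is large. A subrelation of $\cR$ is hyperfinite if it is treeable, or if it is Borel reducible to the orbit relation of a free Borel action of a countable group.
\end{cor}

\begin{remark}
Furman \cite{Fu99} constructed relations that are not generated by a free action. Hjorth \cite{Hj10}, following work of Thomas \cite{Ts09}, constructed relations that are not reducible to a free action on any conull set. Corollary \ref{cor:3} says that both phenomena can be inherited by every non-hyperfinite subrelation. Its statement on treeable subrelations includes a negative answer to the question in \cite{GL09}.
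\end{remark}

Here is the idea of the construction. A measurable graph on a profinite space is determined, up to a small error, at a finite level. The error may tend to zero arbitrarily slowly, so any obstruction we build must survive the deletion of a fixed proportion of edges. Inside each sufficiently non-amenable graph seen at a finite level we choose a periodic forest of large average degree. We then make some of its components finite by Dehn filling, and keep the others non-amenable forever. The two kinds of components lie over the same finite graph, so a cocycle can hardly tell them apart. This forces its kernel to be non-amenable. A non-amenable kernel, in turn, leaves enough room to lift a fixed proportion of the Cayley graph of a quotient group to such a forest. The finite components then show that the quotient is amenable.

Several ingredients are borrowed. The forests come from a periodic version of the percolation used in \cite{PS00,GL09}. Placing finite graphs in quotients of hyperbolic groups under a spectral radius bound is Gromov's idea \cite{Gr03}, and Ollivier \cite{Ol05} controlled the spectral radius of random quotients. Osajda \cite{Os18} used special cube complexes to keep such quotients residually finite. The averaging in \S\ref{sec:fill} adapts the usual proof of exactness for hyperbolic and relatively hyperbolic groups \cite{BO08,Oz06}.

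{\bf Organization:} \S\ref{sec:weights} fixes notation and \S\ref{sec:stages} describes the towers we use. \S\ref{sec:forest} constructs the forests and \S\ref{sec:fill} controls operator norms under Dehn filling. The relation $\cR$ is built in \S\ref{sec:relation} and the theorems are proved in \S\ref{sec:proofs}.

\section{Weights and coverings}\label{sec:weights}

Let $F=\langle a,b\rangle$ be free of rank two. All $F$-sets are right $F$-sets. For an $F$-set $Z$ let $E(Z)=Z\times(F\setminus\{1\})$. We regard $e=(z,w)$ as a directed edge from $z$ to $zw$. Its {\bf reverse} is $\bar e=(zw,w^{-1})$, which is different from $e$. A {\bf graph} on $Z$ is a subset of $E(Z)$ closed under reversal, so loops and multiple edges are allowed. The degree of $z$ is the number of edges starting at $z$. Isolated vertices are not counted as components.

A {\bf weight} on $Z$ is a bounded function $Q:E(Z)\to[0,\infty)$ with $Q(\bar e)=Q(e)$ that is supported on words of bounded length. It defines a self-adjoint operator
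$$Qf(z)=\sum_w Q(z,w)f(zw)$$
on $\ell^2(Z)$. Its norm $\|Q\|_Z$ is the supremum of $\langle Qf,f\rangle$ over finitely supported unit vectors $f\ge0$. We identify a graph with its indicator function. Let $P$ be the weight equal to $1/4$ on words of length one, so that $\|P\|_F=\sqrt3/2$.

Weights and graphs pull back along $F$-maps. We keep the same letter for the pullback, sometimes with a subscript. If $Z$ has an invariant probability measure $\mu$ (the uniform one when $Z$ is finite), the {\bf mass} of $Q$ is
$$m(Q)=\int\sum_wQ(z,w)\,d\mu(z).$$
The mass of a graph is its average degree.

\begin{lem}\label{lem:cover}
\begin{enumerate}
\item Pulling back along an $F$-map, or along any covering of graphs, does not increase the norm. More precisely, let $f\ge0$ be a finitely supported function upstairs and let $\bar f(z)$ be the $\ell^2$-norm of $f$ on the fiber over $z$. Then $\|\bar f\|=\|f\|$ and $\langle Qf,f\rangle\le\langle Q\bar f,\bar f\rangle$.
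\item Consider a measure-preserving Borel graph of bounded degree on a probability space. If its adjacency operator has norm at most $\beta$ on a.e.\ component and its average degree exceeds $\beta$, then it generates a non-hyperfinite relation.
\end{enumerate}
\end{lem}

\begin{proof}
The lifts of an edge give a bijection between the fibers over its endpoints, so (1) follows from Cauchy--Schwarz. In (2), if the relation were hyperfinite then some finite subrelation would contain nearly all edges. One of its classes would span a finite subgraph of average degree greater than $\beta$. Testing on the indicator function of that class gives a contradiction.
\end{proof}

A relation is {\bf nowhere hyperfinite} if none of its restrictions to sets of positive measure is hyperfinite. Every relation has a largest set on which it is hyperfinite, and it is nowhere hyperfinite on the complement.

\begin{lem}\label{lem:gap}
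Let $\cS$ be a nowhere hyperfinite relation on $B$ and let $0<\kappa\le1/2$. There is a symmetric Borel function $W:\cS\to[0,1]$, vanishing on the diagonal, such that $\sum_yW(x,y)\le1$ for every $x$, the operator $W$ has norm at most $\kappa$ on $\ell^2$ of a.e.\ class, and
$$\int_B\sum_yW(x,y)\,d\mu(x)\ge\mu(B)/2.$$
\end{lem}

\begin{proof}
Let $B'\subset B$ have positive measure. An increasing union of hyperfinite relations is hyperfinite, so $\cS$ contains a non-hyperfinite graph of bounded degree on $B'$. By Kaimanovich's theorem \cite[Theorem 2]{Ka97} there is $B''\subset B'$ of positive measure on which the induced graph has isoperimetric constant bounded away from zero. By Cheeger's inequality the symmetric lazy random walk on this induced graph has norm less than $1$. Some power of it has norm at most $\kappa$. Exhaust $B$ by countably many disjoint sets $B''$ and add the resulting operators. Finally erase the diagonal entries, each of which is at most $\kappa$.
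\end{proof}

For a finite subset $\Sigma$ of a group $\Gamma$, let $\|\Sigma\|$ be the norm of the operator $f\mapsto\sum_{\gamma\in\Sigma}f(\cdot\,\gamma)$ on $\ell^2(\Gamma)$.

\begin{lem}\label{lem:count}
Let $c:\cS\to\Gamma$ be a cocycle and $Z$ a finite subset of an $\cS$-class. Suppose that for each $\gamma\in\Sigma$ we have a set $Z_\gamma\subset Z$ and an injection $\phi_\gamma:Z_\gamma\to Z$ with $c(z,\phi_\gamma z)=\gamma$. Then $\sum_{\gamma\in\Sigma}|Z_\gamma|\le\|\Sigma\|\,|Z|$.
\end{lem}

\begin{proof}
Fix $z_0\in Z$ and let $n(g)$ be the number of $z\in Z$ with $c(z_0,z)=g$. At most $\min(n(g),n(g\gamma))$ of these points lie in $Z_\gamma$. Hence
$$\sum_\gamma|Z_\gamma|\le\sum_{g,\gamma}\sqrt{n(g)n(g\gamma)}\le\|\Sigma\|\sum_gn(g).\qedhere$$
\end{proof}

\section{Stages and their limits}\label{sec:stages}

We call a group {\bf special} if it is word hyperbolic and has a finite-index subgroup that is the fundamental group of a compact special cube complex. Finitely generated free groups are special, and so are finite-index subgroups of special groups. By Haglund and Wise \cite{HW08}, a special group is residually finite and virtually torsion-free, and its quasiconvex subgroups are separable.

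\begin{defn}[Stages]
A {\bf stage} is a pair $(Y,G)$, where $Y$ is a transitive $F$-set and $G$ is a special group acting freely on $Y$ on the left, commuting with $F$, with finite quotient $V=G\backslash Y$. A {\bf successor} of $(Y,G)$ is a stage of the form $(K\backslash Y,G_1/K)$, where $G_1\le G$ has finite index and $K\vartriangleleft G_1$.
\end{defn}

We give $Y$ the path metric $d$ of its Schreier graph. It is quasi-isometric to $G$, hence hyperbolic, and its balls of radius $t$ have at most $5^t$ points. By residual finiteness, we can pass to a finite-index subgroup of $G$ and make $Y\to V$ injective on all balls of a given radius.

Let $(Y_j,G_j)_{j\ge0}$ be a sequence of stages, each a successor of the previous one. It gives $F$-maps
$$Y_0\to Y_1\to Y_2\to\cdots\to V_2\to V_1\to V_0.$$
Let $X$ be the inverse limit of the $V_j$ and $\mu$ the limit of the uniform measures. The action of $F$ preserves $\mu$. It is ergodic because it is transitive on each $V_j$.

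\begin{lem}\label{lem:limit}
\begin{enumerate}
\item If $x\in X$ and $y\in Y_j$ have the same image in $V_j$, there is an $F$-map $Y_j\to X$ taking $y$ to $x$.
\item Suppose that for every $t$ there are arbitrarily large $l$ for which $Y_l\to V_l$ is injective on balls of radius $t$. If $Q$ is a weight on $V_j$ and $\|Q\|_{Y_l}\le\beta$ for all $l\ge j$, then $Q$ has norm at most $\beta$ on every orbit in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $yw=y$ and let $l\ge j$. Choose $y'\in Y_j$ with the same image in $V_l$ as $x$. Then $y'\in G_jy$, so $y'w=y'$. Thus $w$ fixes the image of $x$ in every $V_l$, and so $xw=x$.

(2) The map $Y_l\to V_l$ factors through the map in (1). So every ball in an orbit lifts bijectively to a ball in some $Y_l$. A finitely supported function on the orbit therefore lifts to some $Y_l$ with the same norm and the same value of $\langle Qf,f\rangle$.
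\end{proof}

\section{Periodic forests}\label{sec:forest}

\begin{defn}[Patterns]
A {\bf pattern} on a finite $F$-set $V$ consists of a nonempty set $A\subset V$, a finite graph $H$ on $V$ with all endpoints in $A$, an integer $D\ge1000$, and a labelling $\ell:H\to\{1,\dots,D\}$. We write $\alpha=|A|/|V|$. A subgraph of $H$ is {\bf proper} if distinct edges starting at the same vertex have distinct labels.

Suppose $V=G\backslash Y$ for a stage $(Y,G)$. The pattern is {\bf feasible} at this stage if there is a weight $p$ on $V$, supported on $H$, such that
\begin{equation}\label{eq:feasible}
\|p\|_Y\le\frac1{10},\qquad m(p)\ge\frac{D\alpha}{100},\qquad \sum_{w:\,\ell(v,w)=i}p(v,w)\le\frac1{10}\quad\text{for all }v,i.
\end{equation}
\end{defn}

Patterns pull back along $F$-maps of finite transitive $F$-sets, with the same $D$ and $\alpha$.

We need the following inequality of Ancona \cite{An88}; see also \cite[\S27]{Wo00}.

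\begin{thm}\label{thm:ancona}
Consider a uniformly irreducible Markov chain of bounded range, with spectral radius less than $1$, on a hyperbolic graph of bounded degree. Let $g$ be its Green function. For every $r$ there is $C$ such that
\begin{equation}\label{eq:ancona}
g(x,z)\le C\,g(x,y)\,g(y,z)
\end{equation}
whenever $y$ is within distance $r$ of a geodesic from $x$ to $z$.
\end{thm}

Let $(Y,G)$ be a stage with $Y$ infinite. Then \eqref{eq:ancona} also holds for $g=\sum_{n\ge0}t^{-n}Q^n$, where $Q$ is a weight on $V$ with $Q\ge\epsilon P$ for some $\epsilon>0$, and $t>\|Q\|_Y$. Indeed, a limit of the functions $g(\cdot,z)/g(o,z)$ as $z\to\infty$ is a positive function $h$ with $Qh=th$. The ratios of $h$ at adjacent points are bounded. So the chain with transition probabilities $Q(y,z)h(z)/(t\,h(y))$ satisfies the hypotheses of Theorem \ref{thm:ancona}, and its Green function is $g(y,z)h(z)/h(y)$.

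\begin{prop}\label{prop:forest}
Let $(Y,G)$ be a stage with $Y$ infinite, together with a feasible pattern. Let $\cQ$ be a finite set of weights on $V$ and let $\epsilon>0$. There are a torsion-free subgroup $G'\le G$ of finite index and a proper subgraph $\Theta$ of $H$ on $V'=G'\backslash Y$ with $m(\Theta)\ge D\alpha/200$ such that the following hold. Here $Z,Z'$ are components of $\Theta_Y$ and $\Pi_Z$ is the stabilizer of $Z$ in $G'$.
\begin{enumerate}
\item $Z$ is a tree, and $\Pi_Z$ acts cocompactly on it and is quasiconvex in $G'$.
\item $\Pi_Z\cap\Pi_{Z'}$ is trivial if $Z\ne Z'$.
\item $\|Q\|_{\Pi_Z\backslash Y}\le\|Q\|_Y+2\epsilon$ for every $Q\in\cQ$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p$ satisfy \eqref{eq:feasible} and let $L$ bound the lengths of the words in $H$. Write $p^n(x,y)$ for the matrix entries of $p^n$ on $\ell^2(Y)$. Note that $p\le1/10$ and $\|p^n\delta_x\|\le10^{-n}$.

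{\bf Constants.} By the local-to-global principle and the stability of quasigeodesics \cite[Chapter 5]{GH90}, there are integers $n_1$ and $r$ with the following property. Suppose that a sequence $(y_i)$ in $Y$ satisfies
\begin{equation}\label{eq:local}
|i-j|\le d(y_i,y_j)\le L|i-j|\qquad\text{whenever }|i-j|\le n_1.
\end{equation}
Then $d(y_i,y_j)\ge|i-j|/r-r$ for all $i,j$, and for $i\le j\le k$ the point $y_j$ is within $r$ of a geodesic from $y_i$ to $y_k$. Moreover, two such bi-infinite sequences at finite Hausdorff distance are at Hausdorff distance at most $r$.

For $Q\in\cQ$ put $t_Q=\|Q\|_Y+2\epsilon$ and
$$g_Q=\sum_{j\ge0}t_Q^{-j}(Q+\epsilon P)^j.$$
This is a bounded operator on $\ell^2(Y)$. Choose $C$ so that \eqref{eq:ancona} holds with this $r$ for all the $g_Q$. Let $n$ be a large integer, specified below, and put $n'=r(Ln+3r)$. Finally choose $G'$ torsion-free and such that $Y\to V'$ is injective on balls of radius $L(n_1+n+n'+2)+r$.

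{\bf Percolation.} Declare each pair $\{e,\bar e\}$ of edges of $V'$ open with probability $p(e)$, independently, and lift the open edges to $Y$. A {\bf trail} is a path that uses each pair $\{e,\bar e\}$ at most once. Obtain $\Theta$ from the open graph by deleting the following edges and their reverses.
\begin{enumerate}
\item[(a)] Every open edge that has the same initial vertex and label as another open edge, other than its own reverse.
\item[(b)] The first edge of every open trail of length $j\le n_1$ whose endpoints are at distance less than $j$.
\item[(c)] All edges at $x$, if $\sum g_Q(x,y)>1/(2C)$ for some $Q\in\cQ$. The sum is over open trails of length $n$ starting at $x$, and $y$ is the endpoint.
\item[(d)] All edges at $x$, if there are two edge-disjoint open trails, one of length $n$ from $x$ to a point $y$, and one of length at most $n'$ from the $r$-ball around $x$ to the $r$-ball around $y$.
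\end{enumerate}
These rules are $G'$-invariant, so $\Theta$ is a graph on $V'$. By the choice of $G'$, the edges involved in any one of these conditions are open independently.

The open graph has expected mass $m(p)$. Rule (a) removes expected mass at most $m(p)/5$. The expected number of trails in (b) that start at a given point is at most $\sum_{j\ge1}5^j10^{-j}=1$. These trails start above $A$, so (b) removes expected mass at most $2\alpha$.

The sum in (c) has expectation at most $\langle p^n\delta_x,g_Q\delta_x\rangle\le10^{-n}\|g_Q\|$. For (d), note that the matrix with entries $1_{d(y,y')\le r}$ has norm at most $5^r$. So the expected number of pairs of trails is at most
$$\sum_{j\ge0}\ \sum_{d(x,x')\le r}\ \sum_{d(y,y')\le r}p^n(x,y)\,p^j(x',y')\le5^{2r}\sum_{j\ge0}10^{-n-j}.$$
Both bounds tend to $0$ as $n\to\infty$, and degrees in $H$ are at most $5^L$. By Markov's inequality we can fix $n$ so that (c) and (d) together remove expected mass at most $\alpha$. The expected mass of $\Theta$ is then at least
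$$\tfrac45m(p)-3\alpha\ge D\alpha/200.$$
Fix an outcome with $m(\Theta)\ge D\alpha/200$.

{\bf Verification.} By (b), $\Theta_Y$ has no closed trail of length at most $n_1$. So its non-backtracking paths of length at most $n_1$ are trails, and by (b) again the vertices of every non-backtracking path satisfy \eqref{eq:local}. A cycle would give a bounded infinite path of this kind. Hence $\Theta_Y$ is a forest whose components are quasi-isometrically embedded in $Y$. It has no loops, so it is proper by (a). Since $V'$ is finite, $\Pi_Z$ acts cocompactly on $Z$. This proves (1).

Suppose a nontrivial element stabilizes distinct components $Z$ and $Z'$. It has infinite order and acts freely, so it has an axis in each of these trees. The two axes are at Hausdorff distance at most $r$. Take a segment of length $n$ on the first axis. Its endpoints are within $r$ of two points of the second axis, and these bound a segment of length at most $n'$. This contradicts (d) and proves (2).

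For (3), fix $x\in Z$ and write $g=g_Q$. Cut the path in $Z$ from $x$ to $z$ into blocks of length $n$ and a shorter final block. Apply \eqref{eq:ancona} at the end of each full block and then use (c). This gives
$$\sum_{z\in Z}g(x,z)\le M\sum_{j\ge0}\Big(C\cdot\frac1{2C}\Big)^j<\infty,$$
where $M$ bounds the sum of $g(y,z)$ over all $z$ within distance $Ln$ of any given $y$. The function $u(y)=\sum_{h\in\Pi_Z}g(y,hx)$ is therefore finite at $x$. It is positive and $\Pi_Z$-invariant, and $(Q+\epsilon P)u\le t_Qu$. In particular it is finite everywhere. The Schur test on $\Pi_Z\backslash Y$ gives $\|Q\|_{\Pi_Z\backslash Y}\le t_Q$.
\end{proof}

\section{Dehn filling and operator norms}\label{sec:fill}

Let $G$ be a torsion-free special group. Let $\Pi_1,\dots,\Pi_k$ be nontrivial quasiconvex subgroups that form a {\bf malnormal} family: $g\Pi_ig^{-1}\cap\Pi_j$ is trivial unless $i=j$ and $g\in\Pi_i$. Then $G$ is hyperbolic relative to this family \cite[Theorem 7.11]{Bw12}. Given finite-index normal subgroups $N_i\vartriangleleft\Pi_i$, let $K$ be the normal closure of their union in $G$. Put $\bar G=G/K$, and use bars for images in $\bar G$.

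Fix a finite generating set $T$ of $G$ that contains generators of each $\Pi_i$. The {\bf cusped space} $\cX$ is the Cayley graph of $\bar G$ with a horoball attached along each left coset of each $\bar\Pi_i$. The horoball on a coset has vertices $(g,j)$, with $g$ in the coset and {\bf depth} $j\ge0$. It has an edge from $(g,j)$ to $(g,j+1)$, and an edge from $(g,j)$ to $(g',j)$ when $g$ and $g'$ are at distance at most $2^j$ in the Cayley graph of the coset. Vertices of depth zero are identified with elements of $\bar G$.

The first statement below is Wise's Malnormal Special Quotient Theorem \cite{Wi21}, in the form given in \cite[\S2]{AGM16}. The second is \cite[Proposition 2.3]{AGM09}.

\begin{thm}\label{thm:msqt}
\begin{enumerate}
\item There are finite-index subgroups $\dot\Pi_i\le\Pi_i$ such that $\bar G$ is special whenever $N_i\le\dot\Pi_i$ for all $i$.
\item There are a number $\delta$ and a finite set in $G\setminus\{1\}$ such that $\cX$ is $\delta$-hyperbolic whenever all the $N_i$ avoid this set.
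\end{enumerate}
\end{thm}

\begin{lem}\label{lem:partition}
For every $\eta>0$ there is $r$ with the following property. For every filling as in Theorem \ref{thm:msqt}(2) there are functions $\xi_\omega:\bar G\to[0,1]$ such that
\begin{enumerate}
\item $\sum_\omega\xi_\omega^2=1$;
\item $\sum_\omega(\xi_\omega(g)-\xi_\omega(g'))^2\le\eta$ whenever $g$ and $g'$ are adjacent;
\item each $\xi_\omega$ is supported within word distance $r$ of a left coset of some $\bar\Pi_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $|g|$ for the distance from $1$ to $g$ in $\cX$. Increase $\delta$ to a positive integer such that two geodesics issuing from $1$ stay $\delta$-close until the time given by the Gromov product of their endpoints.

Define the {\bf tag} of a vertex of $\cX$ to be the vertex itself if its depth is at most $\delta$, and otherwise the horoball containing it. A ball of radius $\delta$ carries at most $M$ tags, with $M$ independent of the filling. Indeed, if its center has depth greater than $2\delta$, it carries just one tag. Otherwise it lies at depth at most $3\delta$, where valences are bounded independently of the filling.

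Fix an integer $n\ge8M/\eta$. For $g\in\bar G$ let $I(g)$ be the set of integers $s$ with $|g|-3n\le s<|g|-2n$. For $s\in I(g)$ and $1\le j\le n$, consider all geodesics from $1$ to vertices within distance $j$ of $g$. Let $J(g,j,s)$ be the set of tags of their vertices at time $\max(s,0)$. All these vertices lie within $\delta$ of a single vertex, which is within $3n$ of $g$. So $1\le|J(g,j,s)|\le M$. For a tag $\tau$ put
$$f_g(\tau,s)=|\{j\in\{1,\dots,n\}:\tau\in J(g,j,s)\}|$$
if $s\in I(g)$, and $f_g(\tau,s)=0$ otherwise. Then $\|f_g\|_1\ge n^2$.

Let $g,g'$ be adjacent. For $s\in I(g)\cap I(g')$ and $j<n$ we have $J(g,j,s)\subset J(g',j+1,s)$, and vice versa. So $f_g(\cdot,s)$ and $f_{g'}(\cdot,s)$ differ by at most $1$, on at most $2M$ tags. At most two integers $s$ lie in just one of $I(g)$ and $I(g')$, and each contributes at most $Mn$. Hence $\|f_g-f_{g'}\|_1\le4Mn$. For $\omega=(\tau,s)$ define
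$$\xi_\omega(g)=\big(f_g(\omega)/\|f_g\|_1\big)^{1/2}.$$
Then (1) holds, and the sum in (2) is at most $8M/n\le\eta$.

If $\xi_{(\tau,s)}(g)>0$ then $g$ is within $3n+\delta$ of a vertex with tag $\tau$. So $g$ is within $t=3n+2\delta$, in $\cX$, of a coset that depends only on $\tau$. A path of length at most $t$ between vertices of depth zero stays at depth at most $t$. Its endpoints are therefore at word distance at most $t2^t$. This proves (3) with $r=t2^t$.
\end{proof}

\begin{prop}\label{prop:fill}
Let $(Y,G)$ be a stage with $G$ and $\Pi_1,\dots,\Pi_k$ as above. Let $\cQ$ be a finite set of weights on $V$ and let $\epsilon>0$. The subgroups $N_i$ can be chosen so that $\bar G$ is special and
$$\|Q\|_{K\backslash Y}\le\max_i\|Q\|_{\Pi_i\backslash Y}+\epsilon\qquad\text{for all }Q\in\cQ.$$
\end{prop}

\begin{proof}
Choose a $G$-equivariant map $q:Y\to G$. Its fibers are finite. Let $L$ bound the lengths of the words occurring in $\cQ$. Take $T$ to contain the finitely many nontrivial elements $q(y)^{-1}q(yw)$ with $|w|\le L$. Let $0<\eta<1$ be small and let $r$ be given by Lemma \ref{lem:partition}. Let $\Phi\subset Y$ be the preimage under $q$ of the $r$-ball in $G$, and let $\Phi^+$ be its $L$-neighborhood.

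Only finitely many elements of $G$ take a point of $\Phi^+$ to a point of $\Phi^+$. By separability there is a finite-index normal subgroup $G^*\vartriangleleft G$ such that, for each $i$, any of these elements that lies in $\Pi_iG^*$ lies in $\Pi_i$. We may also assume that $G^*$ avoids the finite set in Theorem \ref{thm:msqt}(2). Choose $N_i\le\dot\Pi_i\cap G^*$. Then $\bar G$ is special. Since $K\le G^*$, the map $\Pi_i\backslash Y\to\Pi_iK\backslash Y$ is injective on the image of $\Phi^+$.

Put $\bar Y=K\backslash Y$ and pull the functions $\xi_\omega$ back along the map $\bar Y\to\bar G$ induced by $q$. Fix $Q\in\cQ$, let $\beta=\max_i\|Q\|_{\Pi_i\backslash Y}$, and let $f\ge0$ be finitely supported on $\bar Y$.

After translation by an element of $\bar G$, the function $\xi_\omega f$ is supported on the image of $\Pi_i\Phi$ for some $i$. Push it down to $\Pi_iK\backslash Y$ as in Lemma \ref{lem:cover}(1). The resulting function is supported on the image of $\Phi$, so it lifts to $\Pi_i\backslash Y$ with the same norm and the same value of the quadratic form. Hence
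$$\langle Q(\xi_\omega f),\xi_\omega f\rangle\le\beta\|\xi_\omega f\|^2.$$
On the other hand,
\begin{align*}
\langle Qf,f\rangle-\sum_\omega\langle Q(\xi_\omega f),\xi_\omega f\rangle
&=\frac12\sum_{(y,w)}Q(y,w)f(y)f(yw)\sum_\omega(\xi_\omega(y)-\xi_\omega(yw))^2\\
&\le\frac\eta2\langle Qf,f\rangle.
\end{align*}
Therefore $\|Q\|_{\bar Y}\le\beta/(1-\eta/2)$. The numbers $\beta$ do not depend on the filling, so it suffices to have chosen $\eta$ small enough.
\end{proof}

\section{The equivalence relation}\label{sec:relation}

A {\bf list} for a stage $(Y,G)$ is a finite set of pairs $(Q,\beta)$, where $Q$ is a weight on $V$ and $\|Q\|_Y<\beta$. We always require the list to contain $(P,9/10)$, so $Y$ is infinite.

\begin{prop}\label{prop:step}
Suppose we are given a stage $(Y,G)$, a list and a feasible pattern. Then there are a successor $(\bar Y,\bar G)$ with quotient $\bar V$, a factorization $\bar V\to V'\to V$ into $F$-maps, and a proper subgraph $\Theta$ of $H$ on $V'$ with $m(\Theta)\ge D\alpha/200$. The components of $\Theta_{\bar V}$ can be divided into {\bf closed} and {\bf open} ones, with unions $\Theta^\cl$ and $\Theta^\op$, so that the following hold.
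\begin{enumerate}
\item For each component $\Delta$ of $\Theta$ there is $s\in[1/3,1/2]$ such that, over every vertex of $\Delta$, the proportion of points of $\bar V$ lying on closed components is $s$.
\item All components of $\Theta^\cl_{\bar Y}$ are finite.
\item $\|\Theta^\op\|_{\bar Y}<3\sqrt D$.
\item $\|Q\|_{\bar Y}<\beta$ for every $(Q,\beta)$ in the list.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $0<\epsilon<1$ with $\|Q\|_Y+3\epsilon<\beta$ for every pair in the list. Apply Proposition \ref{prop:forest} to obtain $G'$, $V'$ and $\Theta$. For each component $\Delta$ of $\Theta$ let $\Pi_\Delta$ be the stabilizer of a component of $\Theta_Y$ above it. Since $\|P\|_{\Pi_\Delta\backslash Y}<1$, we have $\Pi_\Delta\ne G'$. By separability there is a finite-index normal subgroup $G''\vartriangleleft G'$ with $\Pi_\Delta G''\ne G'$ for all $\Delta$.

Put $\bar V=G''\backslash Y$. The preimage of $\Delta$ in $\bar V$ has $n_\Delta=[G':\Pi_\Delta G'']\ge2$ components. They are permuted transitively by $G'/G''$, so they cover $\Delta$ with equal degrees. Declare $\lfloor n_\Delta/2\rfloor$ of them closed and the others open. This gives (1).

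Choose one representative from each $G''$-orbit of infinite components of $\Theta^\cl_Y$, and let $\Pi_1,\dots,\Pi_k$ be their stabilizers in $G''$. If there are none, take $(Y,G'')$ as the successor; then (3) holds because a forest with degrees at most $D$ has norm at most $2\sqrt D$. Otherwise, by Proposition \ref{prop:forest}, the $\Pi_i$ form a malnormal family of nontrivial quasiconvex subgroups. By part (3) of that proposition and Lemma \ref{lem:cover}(1),
$$\|Q\|_{\Pi_i\backslash Y}\le\|Q\|_Y+2\epsilon$$
for every $Q$ in the list. Each $\Pi_i$ meets the stabilizer of each open component trivially. So $\Theta^\op$ lifts to a forest on $\Pi_i\backslash Y$, with degrees at most $D$ because $\Theta$ is proper. Hence $\|\Theta^\op\|_{\Pi_i\backslash Y}\le2\sqrt D$.

Apply Proposition \ref{prop:fill} to $(Y,G'')$, with the weights in the list and the weight $\Theta^\op$. Put $\bar Y=K\backslash Y$ and $\bar G=G''/K$. This gives (3) and (4). Statement (2) holds because $K$ contains a finite-index subgroup of each $\Pi_i$.
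\end{proof}

We now build the tower. Start with the stage $(F,F)$ and the list $\{(P,9/10)\}$. For $k=1,2,\dots$ perform the following round.
\begin{itemize}
\item Pass to a finite-index subgroup so that $Y\to V$ is injective on balls of radius $k$. Call this quotient $V^{(k)}$.
\item There are finitely many patterns on $V^{(k)}$ with $D\le k$ and words of length at most $k$. Treat them one after another. If the pullback of a pattern is feasible at the current stage, move to the successor given by Proposition \ref{prop:step} and add $(\Theta^\op,3\sqrt D)$ to the list. Otherwise do nothing.
\end{itemize}
Let $(X,\mu)$ be the limit of all the stages that occur, and let $\cR$ be the orbit relation of $F$ on $X$. It is ergodic. By Lemma \ref{lem:limit}(2), a weight that enters the list with bound $\beta$ has norm at most $\beta$ on every orbit. In particular the Schreier graph $4P$ has degree $4$ and norm at most $3.6$. By Lemma \ref{lem:cover}(2), $\cR$ is not hyperfinite.

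The next proposition contains everything else we need to know about $\cR$.

\begin{prop}\label{prop:key}
Let $B\subset X$ have positive measure and let $D\ge1000$. Let $p\ge0$ be a symmetric Borel function on $\cR\cap(B\times B)$ that vanishes on the diagonal. Let $\ell$ and $c$ be Borel functions on $\{p>0\}$, with values in $\{1,\dots,D\}$ and in a countable set respectively. Suppose that $p$ has norm at most $1/10$ on a.e.\ class, and that
$$\int\sum_yp(x,y)\,d\mu(x)\ge\frac{D\mu(B)}{40},\qquad\sum_{y:\,\ell(x,y)=i}p(x,y)\le\frac1{10}\quad\text{for all }x,i.$$
Then there are $\alpha>0$, a finite factor $V'$ of $X$, a graph $\Theta$ on $V'$, functions $\ell_0$ and $c_0$ on $\Theta$, and a Borel division of the components of $\Theta_X$ into closed and open ones, such that the following hold.
\begin{enumerate}
\item $\Theta$ is proper for $\ell_0$, it has mass at least $D\alpha/200$, and its vertices form a proportion at most $\alpha$ of $V'$.
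\item For each component $\Delta$ of $\Theta$ there is $s\in[1/3,1/2]$ such that the points on closed components have relative measure $s$ in the fiber over every vertex of $\Delta$.
\item Closed components are finite, and open components have norm at most $3\sqrt D$.
\item Call an edge $(x,w)$ of $\Theta_X$ {\bf good} if $p(x,xw)>0$, the values of $\ell$ and $c$ at $(x,xw)$ equal those of $\ell_0$ and $c_0$ at the image of the edge, and the same holds for its reverse. Call it {\bf bad} otherwise. The bad edges have mass at most $\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
For distinct $\cR$-related points choose, in a Borel way, a word $w(x,y)$ with $x\,w(x,y)=y$ and $w(y,x)=w(x,y)^{-1}$. Use these words to transport $p$, $\ell$ and $c$ to $E(X)$. Discarding the words of length greater than some $L$, we may assume that $p$ is a weight on $X$ with $m(p)\ge D\mu(B)/50$. Its support $H^*$ has finite mass.

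The factors $V^{(k)}$ generate the $\sigma$-algebra of $X$. So for some $k\ge\max(L,D)$ there are a pattern $(A,H,D,\ell_0)$ on $V^{(k)}$, with words of length at most $L$, and a function $c_0$ on $H$ with the following properties. First, the preimage of $A$ differs from $B$ by a set of measure at most $\mu(B)/4$. Second, let $H'$ be the set of edges $e\in H_X\cap H^*$ such that $\ell=\ell_0$ and $c=c_0$ at both $e$ and $\bar e$. Then $(H_X\cup H^*)\setminus H'$ has mass at most $\mu(B)/4$.

Thus $3\mu(B)/4\le\alpha\le5\mu(B)/4$. The restriction $p'$ of $p$ to $H'$ satisfies
$$m(p')\ge\frac{D\mu(B)}{50}-\frac{\mu(B)}{40}\ge\frac{D\alpha}{100}.$$

Let $(Y,G)$ be the stage at which this pattern was treated. We claim it was feasible there. For $v\in V$ let $p''(v,w)$ be the average of $p'(x,w)$ over the points $x$ in the fiber over $v$. Right multiplication by $w$ maps fibers to fibers and preserves $\mu$, so $p''$ is a weight on $V$. It is supported on the pullback of $H$ and satisfies the last two conditions in \eqref{eq:feasible}.

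To bound its norm, fix $y_0\in Y$. For $x$ in the fiber over the image of $y_0$, let $\phi_x:Y\to X$ be the $F$-map with $\phi_x(y_0)=x$, given by Lemma \ref{lem:limit}(1). The pullback of $p''$ to $Y$ is the average over $x$ of the weights $\phi_x^*p'$. Almost every one of these has norm at most $1/10$, by Lemma \ref{lem:cover}(1). Hence $\|p''\|_Y\le1/10$, which proves the claim.

So Proposition \ref{prop:step} was applied to this pattern. Take $V'$ and $\Theta$ from that application, and pull back $\ell_0$, $c_0$, $\Theta^\cl$ and $\Theta^\op$. Statements (1) and (2) are immediate. By Lemma \ref{lem:limit}(1), each closed component in $X$ is the image of a closed component in $\bar Y$, so it is finite. The bound on open components holds because $\Theta^\op$ entered the list. Finally, every bad edge lies in $H_X\setminus H'$, which has mass at most $\mu(B)/4\le\alpha$.
\end{proof}

\section{Cocycles of subrelations}\label{sec:proofs}

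\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\cS$ be a non-hyperfinite subrelation and $c:\cS\to\Gamma$ a cocycle. After restricting, we may assume that $\cS$ is nowhere hyperfinite on its domain $B$. Put $D=10^7$, take $W$ from Lemma \ref{lem:gap} with $\kappa=1/D$, and let $p=DW/20$.

The operator $p$ has norm at most $1/20$, so its entries are at most $1/20$. Its row sums are at most $D/20$. Enumerate the class of each $x$ using a fixed enumeration of $F$. Label the pairs $(x,y)$ in this order, moving to a new label as soon as the total of $p$ on the current label exceeds $1/20$. This uses at most $D$ labels, each with total at most $1/10$. So Proposition \ref{prop:key} applies to $p$, this labelling and $c$.

For a component $\Delta$ of $\Theta$, let $v_\Delta$ be the proportion of points of $V'$ lying on $\Delta$, and let $b_\Delta$ be the mass of the bad edges above $\Delta$. Then $\sum_\Delta v_\Delta\le\alpha$ and
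$$\sum_\Delta(m(\Delta)-3b_\Delta)\ge\frac{D\alpha}{200}-3\alpha\ge\frac{D\alpha}{400}.$$
Fix $\Delta$ with $m(\Delta)-3b_\Delta\ge Dv_\Delta/400$.

Let $X^\cl$ and $X^\op$ be the sets of points above $\Delta$ that lie on closed and on open components. Each has measure at least $v_\Delta/3$. Split $b_\Delta=b^\cl+b^\op$ accordingly. The closed components are finite, so by averaging we can choose a closed component $Z$ above $\Delta$ that has at most $3b^\cl/v_\Delta$ bad edges per vertex. Form the fiber product
$$\Omega=\{(z,x)\in Z\times X^\op:\ z\text{ and }x\text{ lie over the same vertex of }\Delta\},$$
with the normalized product of counting measure and $\mu$. For each edge $(v,w)$ of $\Delta$, join every point $(z,x)$ over $v$ to $(zw,xw)$. This defines a measure-preserving graph on $\Omega$ of average degree $m(\Delta)/v_\Delta$. It covers both $Z$ and the open part of $\Theta_X$ above $\Delta$. The measure on $\Omega$ projects to the uniform measure on $Z$, by Proposition \ref{prop:key}(2), and to the normalized measure on $X^\op$.

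Let $\Psi$ be the subgraph formed by the edges whose two projections are both good. Its average degree is at least
$$\frac{m(\Delta)-3b^\cl-3b^\op}{v_\Delta}\ge\frac D{400}>3\sqrt D.$$
Its norm is at most $3\sqrt D$, by Lemma \ref{lem:cover}(1). By Lemma \ref{lem:cover}(2), the relation generated by $\Psi$ is not hyperfinite. The finitely many slices $\Omega_z=\Omega\cap(\{z\}\times X)$ cover $\Omega$, and hyperfiniteness passes from a set to its saturation. So the restriction of this relation to some $\Omega_z$ is not hyperfinite.

Consider a path in $\Psi$ from $(z,x)$ to $(z,x')$. Its two projections are good paths lying over the same path in $\Delta$. Hence $(x,x')\in\cS$, and both $c(x,x')$ and $c(z,z)$ equal the product of $c_0$ along that path. Therefore $c(x,x')=e$. So the second projection embeds the non-hyperfinite relation on $\Omega_z$ into $\Ker(c)$, and $\Ker(c)$ is not hyperfinite.
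\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We have seen that $\cR$ is ergodic and not hyperfinite. To obtain a contradiction, suppose that a non-amenable group $\Gamma$ is a subquotient. Let $\cS$, $c$ and $\theta_\gamma$ witness this, let $B$ be the domain of $\cS$, and put $\cN=\Ker(c)$.

By a theorem of Thom \cite{Th15}, a non-amenable group has finite symmetric subsets $\Sigma$ with $\|\Sigma\|/|\Sigma|$ arbitrarily small. Such sets are large, since $\|\Sigma\|\ge|\Sigma|^{1/2}$. After deleting the identity we obtain a symmetric set $\Sigma\subset\Gamma\setminus\{e\}$ with
\begin{equation}\label{eq:sigma}
D:=|\Sigma|\ge10^4,\qquad\|\Sigma\|<D/1000.
\end{equation}

\noindent{\bf Claim.} $\cN$ is nowhere hyperfinite.

\begin{proof}[Proof of the Claim]
Let $B_0$ be the largest set on which $\cN$ is hyperfinite, and suppose $\mu(B_0)>0$. Each $\theta_\gamma$ permutes the $\cN$-classes, so it preserves $B_0$. By Theorem \ref{thm:2}, $\cS$ is hyperfinite on $B_0$. Some finite subrelation then contains most of the pairs $(x,\theta_\gamma x)$ with $\gamma\in\Sigma$ and $x\in B_0$. One of its classes $Z$ satisfies $\sum_{\gamma\in\Sigma}|Z\cap\theta_\gamma^{-1}Z|\ge D|Z|/2$. This contradicts Lemma \ref{lem:count} and \eqref{eq:sigma}.
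\end{proof}

Apply Lemma \ref{lem:gap} to $\cN$ with $\kappa=1/D$, and extend $W$ by zero. Define
$$U_\gamma(x,y)=W(\theta_\gamma x,y),\qquad p(x,y)=\frac1{20}\sum_{\gamma\in\Sigma}\big(U_\gamma(x,y)+U_\gamma(y,x)\big).$$
The function $U_\gamma$ is supported on $\{c=\gamma\}$. Its row and column sums are at most $1$, and it has the same norm and the same integral as $W$. So $p$ is symmetric and vanishes on the diagonal. It has norm at most $1/10$ and integral at least $D\mu(B)/20$. For every $x$ and every $\gamma\in\Sigma$,
$$\sum_{y:\,c(x,y)=\gamma}p(x,y)\le\frac1{10}.$$
Identify $\Sigma$ with $\{1,\dots,D\}$ and apply Proposition \ref{prop:key} with $\ell=c$.

The good edges on closed components form a graph of mass at least
$$\frac{D\alpha}{600}-\alpha\ge\frac{D\alpha}{1000}.$$
Its components are finite and its vertices have measure at most $\alpha$. So it has a component $Z$ of average degree at least $D/1000$. Good edges lie in $\cS$, so $Z$ is contained in an $\cS$-class.

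Since $\Theta$ is proper, at most one edge of $Z$ starting at a given vertex has a given value of $c$. Let $Z_\gamma$ be the set of vertices at which the value $\gamma$ occurs, and let $\phi_\gamma(z)$ be the endpoint of the corresponding edge. The map $\phi_\gamma$ is injective, because the reverse edges have the value $\gamma^{-1}$. Lemma \ref{lem:count} gives
$$\frac D{1000}\,|Z|\le\sum_{\gamma\in\Sigma}|Z_\gamma|\le\|\Sigma\|\,|Z|,$$
which contradicts \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
A large subrelation would surject onto $\F_2$, contrary to Theorem \ref{thm:1}.

If $\cS$ is treeable, choose a Borel proper edge coloring of a treeing with countably many colors. Reading the colors along paths defines a cocycle into a free product of copies of $\Z/2\Z$. Its kernel is trivial, so $\cS$ is hyperfinite by Theorem \ref{thm:2}.

Finally let $f$ be a Borel reduction of $\cS$ to the orbit relation of a free action of $\Gamma$. The equation $f(x)=c(x,y)f(y)$ defines a cocycle with kernel $\{(x,y):f(x)=f(y)\}$. This relation is smooth and measure-preserving, so almost all of its classes are finite. Theorem \ref{thm:2} applies again.
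\end{proof}

\begin{remark}
The method does not exclude amenable quotients, and we do not claim that $\cR$ has no proper ergodic normal subrelations. We do not know whether there is a non-hyperfinite ergodic relation all of whose proper ergodic subrelations are hyperfinite. An approach along the lines above would need the closed components to be expanders, which Theorem \ref{thm:msqt} does not provide.
\end{remark}

{\small
\begin{thebibliography}{10000000}

\bibitem[AGM09]{AGM09} Ian Agol, Daniel Groves and Jason Fox Manning, Residual finiteness, QCERF and fillings of hyperbolic groups. Geom. Topol. 13 (2009), 1043--1073.

\bibitem[AGM16]{AGM16} Ian Agol, Daniel Groves and Jason Fox Manning, An alternate proof of Wise's Malnormal Special Quotient Theorem. Forum Math. Pi 4 (2016), e1.

\bibitem[An88]{An88} Alano Ancona, Positive harmonic functions and hyperbolicity. Potential theory: surveys and problems, Lecture Notes in Math. 1344, Springer, 1988, 1--23.

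\bibitem[BHI18]{BHI18} Lewis Bowen, Daniel Hoff and Adrian Ioana, von Neumann's problem and extensions of non-amenable equivalence relations. Groups Geom. Dyn. 12 (2018), 399--448.

\bibitem[Bo17]{Bo17} Lewis Bowen, Simple and large equivalence relations. Proc. Amer. Math. Soc. 145 (2017), 215--224.

\bibitem[Bo18]{Bo18} Lewis Bowen, Equivalence relations that act on bundles of hyperbolic spaces. Ergodic Theory Dynam. Systems 38 (2018), 2447--2492.

\bibitem[BO08]{BO08} Nathanial Brown and Narutaka Ozawa, $C^*$-algebras and finite-dimensional approximations. Graduate Studies in Mathematics 88, Amer. Math. Soc., 2008.

\bibitem[Bw12]{Bw12} Brian Bowditch, Relatively hyperbolic groups. Internat. J. Algebra Comput. 22 (2012), 1250016.

\bibitem[CFW81]{CFW81} Alain Connes, Jacob Feldman and Benjamin Weiss, An amenable equivalence relation is generated by a single transformation. Ergodic Theory Dynam. Systems 1 (1981), 431--450.

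\bibitem[FSZ89]{FSZ89} Jacob Feldman, Colin Sutherland and Robert J. Zimmer, Subrelations of ergodic equivalence relations. Ergodic Theory Dynam. Systems 9 (1989), 239--269.

\bibitem[Fu99]{Fu99} Alex Furman, Orbit equivalence rigidity. Ann. of Math. 150 (1999), 1083--1108.

\bibitem[GH90]{GH90} \'Etienne Ghys and Pierre de la Harpe (eds.), Sur les groupes hyperboliques d'apr\`es Mikhael Gromov. Progress in Mathematics 83, Birkh\"auser, 1990.

\bibitem[GL09]{GL09} Damien Gaboriau and Russell Lyons, A measurable-group-theoretic solution to von Neumann's problem. Invent. Math. 177 (2009), 533--540.

\bibitem[Gr03]{Gr03} Misha Gromov, Random walk in random groups. Geom. Funct. Anal. 13 (2003), 73--146.

\bibitem[Hj10]{Hj10} Greg Hjorth, Countable Borel equivalence relations, Borel reducibility, and orbit equivalence. Proceedings of the 10th Asian Logic Conference, World Scientific, 2010.

\bibitem[HW08]{HW08} Fr\'ed\'eric Haglund and Daniel Wise, Special cube complexes. Geom. Funct. Anal. 17 (2008), 1551--1620.

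\bibitem[Ka97]{Ka97} Vadim Kaimanovich, Amenability, hyperfiniteness, and isoperimetric inequalities. C. R. Acad. Sci. Paris S\'er. I Math. 325 (1997), 999--1004.

\bibitem[MT17]{MT17} Benjamin Miller and Anush Tserunyan, Edge sliding and ergodic hyperfinite decomposition. Preprint, 2017.

\bibitem[Ol05]{Ol05} Yann Ollivier, Cogrowth and spectral gap of generic groups. Ann. Inst. Fourier 55 (2005), 289--317.

\bibitem[Os18]{Os18} Damian Osajda, Residually finite non-exact groups. Geom. Funct. Anal. 28 (2018), 509--517.

\bibitem[Oz06]{Oz06} Narutaka Ozawa, Boundary amenability of relatively hyperbolic groups. Topology Appl. 153 (2006), 2624--2630.

\bibitem[PS00]{PS00} Igor Pak and Tatiana Smirnova-Nagnibeda, On non-uniqueness of percolation on nonamenable Cayley graphs. C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000), 495--500.

\bibitem[Th15]{Th15} Andreas Thom, A remark about the spectral radius. Int. Math. Res. Not. 2015, no. 10, 2856--2864.

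\bibitem[Ts09]{Ts09} Simon Thomas, Popa superrigidity and countable Borel equivalence relations. Ann. Pure Appl. Logic 158 (2009), 175--189.

\bibitem[Wi21]{Wi21} Daniel Wise, The structure of groups with a quasiconvex hierarchy. Annals of Mathematics Studies 209, Princeton University Press, 2021.

\bibitem[Wo00]{Wo00} Wolfgang Woess, Random walks on infinite graphs and groups. Cambridge Tracts in Mathematics 138, Cambridge University Press, 2000.

\end{thebibliography}
}
\end{document}
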